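\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\ie}{{\em i.e.\ }}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ol}{\overline}
\newcommand{\ten}{\otimes}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}[1]{\widetilde{#1}}
\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\im}{\opname{im}\nolimits}
\renewcommand{\ker}{\opname{ker}\nolimits}
\newcommand{\ad}{\opname{ad}\nolimits}
\newcommand{\HH}{\opname{HH}\nolimits}

\begin{document}
\title{The Kuranishi space of a smooth and proper dg algebra}
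\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hochschild complex of a dg algebra governs its formal deformations
as a curved $A_\infty$-algebra. We prove that, for every smooth and
proper dg algebra over $\C$, the versal curved deformation converges.
Its base is a finite-dimensional analytic germ, and every nearby
convergent curved $A_\infty$-structure is equivalent to one of its
fibres. We deduce the convergence of the noncommutative period map and
of the Frobenius manifolds attached to Calabi--Yau algebras.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation: from formal to actual deformations}
Smooth and proper dg algebras are the compact manifolds of
noncommutative algebraic geometry. Their deformations are governed by
the Hochschild complex, whose Maurer--Cartan elements are curved
$A_\infty$-algebras. This observation led P.~Nicol\'as to the bar
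derived category \cite{Nicolas}. Since then, much work has gone into
interpreting the curvature over Artinian and complete local rings,
\emph{cf.}\ \cite{KellerLowen, Lurie, LowenVandenBergh, BKP,
LehmannLowen}.

To obtain new noncommutative varieties from this theory, one has to give
the deformation parameter a nonzero value. There are two obstacles.
First, the versal deformation is a formal power series, and there is no
elliptic operator with which to prove that it converges. Second, the
usual invariants collapse when a nonzero curvature appears over a field:
the bar derived category vanishes \cite{KLN}, and so do Hochschild
homology and cohomology, \emph{cf.}\ \cite{Positselski, CaldararuTu}. In
this paper we remove the first obstacle and show that a growth condition
restores the Hochschild invariants. The result is the noncommutative
analogue of M.~Kuranishi's theorem \cite{Kuranishi} on compact complex
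manifolds.

The closest earlier results we know are the following. B.~To\"en proved
that a smooth and proper dg algebra is determined by finitely many of
its higher products \cite{ToenFinitude} (see also
\cite{KontsevichSoibelman}) and is defined over a finitely generated
ring \cite{ToenAnneaux}. This accounts for the deformations without
curvature. For the derived category of a projective manifold, the
formality theorem \cite{Kontsevich} compares the base of the versal
deformation with M.~Gualtieri's space of generalized complex structures
\cite{Gualtieri}, but it only gives a formal family of algebras.
Convergent $A_\infty$-structures on Ext-algebras of sheaves were obtained
by elliptic estimates in Y.~Toda's work \cite{Toda}, and analytic
$A_\infty$-algebras were studied by O.~van Garderen \cite{vanGarderen}.
Our argument needs no geometric origin for the algebra and allows
obstructed deformations.

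\subsection{Contents}
Call a curved $A_\infty$-structure $(m_k)_{k\geq 0}$ on a
finite-dimensional space \emph{convergent} if $\|m_k\|\leq C^{k+1}$ for
some $C$. Let $A$ be a smooth and proper dg algebra over $\C$, graded by
$\Z$ or by $\Z/2$. We prove that
\begin{enumerate}[a)]
\item $A$ has a convergent minimal model $m^0$.
\item There are a holomorphic germ $\kappa:(\HH^2(A),0)\to(\HH^3(A),0)$
and a holomorphic family $m(t)$ of convergent curved
$A_\infty$-structures over $S=\kappa^{-1}(0)$, with $m(0)=m^0$, whose
completion is the miniversal formal curved deformation of $A$.
\item Every convergent deformation of $m^0$ over an analytic germ is
induced from this family, and every convergent curved structure close to
$m^0$ is equivalent to one of its fibres.
\item The Hochschild cohomology of each fibre, computed with convergent
cochains, is finite-dimensional. In the $\Z$-graded case, the
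corresponding Hochschild homology has constant dimension, and the
Gauss--Manin connection and the period map of any convergent deformation
over a smooth base converge.
\item If $A$ is a $\Z$-graded Calabi--Yau algebra, its formal Frobenius
manifolds on $\HH^{even}(A)$ converge. The same holds in the
$\Z/2$-graded case under the hypotheses of subsection \ref{Splittings}.
\end{enumerate}
We do not know whether the germ $S$ is algebraic.

The difficulty is that the Gerstenhaber bracket loses a derivative: a
cochain can be inserted in $k$ places of a cochain with $k$ inputs. So
Kuranishi's iteration does not take place in any obvious Banach space.
In section \ref{Tame}, we show that smoothness and properness provide a
homotopy of the Hochschild complex which only acts at the ends of a
word. Its commutator with an insertion loses no derivative. This is
enough to control the iteration provided that the homotopy has square
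zero, which we achieve by an Eilenberg swindle. In section
\ref{Family}, we prove a), b) and c). Section \ref{Fibres} contains the
proof of d). In section \ref{Frobenius}, we deduce e) from a Gevrey
estimate, following an idea used by H.~Iritani \cite{Iritani} for
quantum cohomology.

\section{Notation}\label{Notation}

The ground field is $\C$. The word `graded' means either `$\Z$-graded' or
`$\Z/2$-graded'. We use the Koszul sign rule, and all commutators are
graded. A unital dg algebra $A$ is \emph{proper} if $H^*A$ is
finite-dimensional, and \emph{smooth} if $A$ is a perfect bimodule. If
$A$ is smooth, every bimodule with finite-dimensional cohomology is
perfect.

Let $H$ be a finite-dimensional graded vector space, $x_1,\dots,x_n$ a
homogeneous basis of the dual of $H[1]$, and
$R=\C\langle\langle x_1,\dots,x_n\rangle\rangle$ the graded dual of the
tensor coalgebra on $H[1]$. The \emph{order} of a series is the least
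length of a word occurring in it. Let $\g=R\ten H[1]$ be the graded Lie
algebra of continuous derivations of $R$. For $\phi\in\g$, we write
$L_\phi$ for the operator $\phi\ten 1$ on any space $R\ten W$. Thus
\[
[\phi,\psi]=L_\phi\psi-(-1)^{|\phi||\psi|}L_\psi\phi .
\]
By the bar construction \cite[Section 4]{Nicolas}, a \emph{curved
$A_\infty$-structure} on $H$ is an element $m\in\g^1$ with $m^2=0$. Its
words of length $k$ encode $m_k$, so that its constant term is the
curvature.

For $f=\sum f_ww\in R$ and $\rho>0$, put
$\|f\|_\rho=\sum|f_w|\rho^{|w|}$. The norm of a tuple of series is the
sum of the norms of its entries, and a subscript $\rho$ denotes the
elements of finite norm. A series is \emph{convergent} if it has finite
norm for some $\rho$. Since $k\sigma^{k-1}(\sigma'-\sigma)\leq\sigma'^k$
for $\sigma<\sigma'$, we have the Cauchy estimate
\begin{equation}\label{cauchy}
\|L_\phi f\|_\sigma\leq(\sigma'-\sigma)^{-1}\|\phi\|_\sigma\|f\|_{\sigma'} .
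\end{equation}

Let $T$ be the analytic germ defined by a proper ideal $I$ of
$\C\{\tau_1,\dots,\tau_r\}$, and let $\fm$ be the maximal ideal. For a
holomorphic germ $f$ with values in a Banach space, we write $f\equiv0$
if its Taylor series vanishes modulo $I+\fm^k$ for all $k$. For values in
$R_\rho$, this means that the coefficient of each word lies in $I$. A
\emph{convergent deformation} over $T$ is a holomorphic germ $m(\tau)$
with values in some $\g^1_\rho$ such that $m(\tau)^2\equiv0$. Two of
them are \emph{equivalent} if $f\,m\equiv m'f$ for a substitution
$f:x_j\mapsto y_j(\tau)$ of degree $0$, where the $y_j$ are holomorphic
with values in some $R_\rho$ and $y_j(0)=x_j$. The $y_j(\tau)$ may have
constant terms. Formal deformations over an Artinian local algebra are
the Maurer--Cartan elements of $(\g,\ad m(0))$ up to gauge equivalence,
and `miniversal' refers to a hull of this functor.

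We attach two complexes to $m$. The first is the \emph{Hochschild
complex} $(\g,\ad m)$. The second is the dual of the non-unital
Hochschild chain complex,
\[
Z=(R\ten H^*)\oplus R/\C .
\]
Its differential consists of the Hochschild differential of the bimodule
$H^*$, of the derivation $m$ on $R/\C$, and of the map
$f\ten x_j\mapsto\pm[f,x_j]$ from the first summand to the second. We
identify $R/\C$ with $R\ten H[1]^*$ by splitting off the last letter.
Both differentials then have the form $L_m+M(m)$, where $M(m)$ is affine
in $m$ and
\begin{equation}\label{M}
\|M(m)-M(m')\|_\sigma\leq C\sigma^{-1}\|m-m'\|_{2\sigma}.
\end{equation}
Indeed, a word of length $k$ of $m$ contributes at most $k$ two-sided
multiplications by words of total length $k-1$ and, on $R/\C$, a right
multiplication followed by the removal of the last letter.

From now on, $A$ is a smooth and proper dg algebra, $H=H^*A$, and $m$ is
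a strictly unital minimal model of $A$ \cite{Lefevre}. This $m$ need not
be convergent.

\section{Tame operators on the bar construction}\label{Tame}

\subsection{Basic notions}\label{Basic}
For $a\in R$, let $\ell_a(f)=af$ and $r_a(f)=(-1)^{|a||f|}fa$. For each
letter $x$, define $\partial_x$ by $\partial_x1=0$ and
$\partial_xr_y=\delta_{xy}$. Up to sign, it removes a final letter $x$.
Notice that $\varepsilon=1-\sum r_x\partial_x$ is the projection onto the
constants.

Let $\cp$ be the algebra of operators generated by the $\ell_x$, $r_x$
and $\partial_x$. It is the direct sum of its subspaces $\cp_k$ of
operators which change the length of words by $k$. If $W$ and $W'$ are
finite-dimensional, an operator $R\ten W\to R\ten W'$ is
\emph{polynomial} if it is a matrix over $\cp$. It is \emph{tame}, of
\emph{order} at least $k_0$, if it is a series $\sum_{k\geq k_0}P_k$ of
matrices $P_k$ over $\cp_k$. Tame operators are closed under composition.
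Two-sided multiplications by formal series are tame, and so are the
operators $M(m)$. An operator which depends on only finitely many
coefficients of its argument is tame as well, since its entries are sums
of operators $\ell_g\varepsilon\partial_{x_{j_1}}\cdots\partial_{x_{j_k}}$.

The next lemma shows that, although $L_\phi$ is unbounded, its
commutators with polynomial operators are bounded.

\begin{lemma}
If $P$ is tame, so is $[L_\phi,P]$, and it is polynomial when $P$ and
$\phi$ are. For $P\in\cp_k$, there is a constant $C$ such that, for all
$\rho$ and all homogeneous $\phi\in\g_\rho$,
\[
\|P\|_\rho\leq C\rho^k,\qquad
\|[L_\phi,P]\|_\rho\leq C\rho^{k-1}\|\phi\|_\rho .
\]
\end{lemma}
\begin{proof}
By the Leibniz rule, it suffices to treat the generators. Their norms
are $\rho$, $\rho$ and $\rho^{-1}$. We have
$[L_\phi,\ell_x]=\ell_{\phi(x)}$ and $[L_\phi,r_x]=r_{\phi(x)}$. The
operator $[L_\phi,\partial_x]$ kills the constants, and the relation
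$\partial_xr_y=\delta_{xy}$ gives
$[L_\phi,\partial_x]r_y=\pm\partial_xr_{\phi(y)}$. Hence
$[L_\phi,\partial_x]=\pm\sum_y\partial_xr_{\phi(y)}\partial_y$, which has
norm at most $\rho^{-2}\|\phi\|_\rho$.
\end{proof}

\subsection{Tame homotopies of Hochschild complexes}\label{Fredholm}
A \emph{tame complex} is a complex $(R\ten W,D)$, with $W$
finite-dimensional, such that $D-L_m$ is tame. By Lemma \ref{Basic}, the
tame complexes and the tame operators form a dg category $\ct$. It has
shifts and cones, and the operators of finite rank form a dg ideal in it.
Call a tame complex \emph{Fredholm} if it becomes contractible modulo this
ideal, \ie if $1-[D,h]$ has finite rank for some tame $h$. The Fredholm
complexes form a thick subcategory of $H^0\ct$.

\begin{proposition}
The complexes $\g$ and $Z$ are Fredholm.
\end{proposition}
\begin{proof}
For a finite-dimensional $A_\infty$-bimodule $V$ over $H$, consider the
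Hochschild cochain complex $C^*(H,V)=R\ten V$. The operations of $V$ and
the components of a not necessarily closed morphism of bimodules act on
cochains by two-sided multiplications. So $C^*(H,?)$ is a dg functor with
values in $\ct$.

The homotopy category of unital $A_\infty$-bimodules over $H$ is the
derived category of $A$-bimodules \cite{Lefevre}. If $V$ is
finite-dimensional and unital, then $V^*$ is perfect because $A$ is
smooth. By dualizing, we see that $V$ lies in the thick subcategory
generated by the finite-dimensional bimodule $(H\ten H)^*$.

Now $C^*(H,(H\ten H)^*)$ is the dual of the two-sided bar construction
$\bigoplus_kH\ten H[1]^{\ten k}\ten H$. On the latter, the map
\[
b[a_1|\dots|a_k]b'\mapsto\pm b[a_1|\dots|a_k|b']1
\]
is a homotopy between the identity and
$b[a_1|\dots|a_k]b'\mapsto\pm m_{k+2}(b,a_1,\dots,a_k,b')[\,]1$, which has
finite rank. The transpose of this homotopy removes the last letter of a
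word, so it is polynomial. Thus $C^*(H,(H\ten H)^*)$ is Fredholm, and so
is $C^*(H,V)$ for every finite-dimensional unital $V$.

This applies to $\g=C^*(H,H)$ and to $C^*(H,H^*)$. The complex $R/\C$ is
contracted by the transpose of
$[a_1|\dots|a_k]\mapsto\pm[a_1|\dots|a_k|1]$, which is also polynomial.
Up to a shift, $Z$ is the cone of a tame morphism between these last two
complexes.
\end{proof}

\subsection{Homotopies of square zero}\label{Swindle}
Let $(X,D)$ be a Fredholm complex and $Y$ its cohomology, which is
finite-dimensional. There are morphisms of complexes $i:Y\to X$ and
$p:X\to Y$, with $p$ depending on only finitely many coefficients, and a
tame operator $h_0$ such that
\[
pi=1,\qquad [D,h_0]=1-\pi,\qquad h_0i=0,\qquad ph_0=0,
\]
where $\pi=ip$. Indeed, let $\pi_0$ be a tame endomorphism of finite rank
which is homotopic to the identity in $\ct$. It vanishes on the series of
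large order. Choose a morphism $i$ inducing the identity in cohomology.
The inclusion $\im\pi_0\to X$ is homotopic to $iq$ for some morphism
$q:\im\pi_0\to Y$, and we put $p=q\pi_0$. The resulting homotopy from
$\pi_0$ to $ip$ factors through $\pi_0$, so it is tame. Finally, compose
the total homotopy on both sides with $1-\pi$.

We also need the homotopy to have square zero. The usual replacement
$h_0Dh_0$ need not be tame, so we enlarge the complex instead. Take
symbols $\beta_j$, $j\geq0$, of degree $0$ and $\alpha_j$, $j\geq1$, of
degree $-1$, and put
\[
X^+=X\beta_0\oplus\prod_{j\geq1}(X\alpha_j\oplus X\beta_j).
\]
Operators on $X$ act diagonally on $X^+$. Let $\varpi$ be the projection
onto $X\beta_0$, and define four operators of square zero by
\[
d\alpha_j=\beta_j,\quad s\beta_j=\alpha_j,\quad
d'\alpha_j=\beta_{j-1},\quad s'\beta_{j-1}=\alpha_j\qquad(j\geq1),
\]
and by zero on the remaining symbols. They commute, in the graded sense,
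with the operators on $X$, and $[d,s]=1-\varpi$, $[d',s']=1$. Write
$M=D-L_m$ and endow $X^+$ with the differential
\[
D^+=L_m+M\varpi+d .
\]
Then $X^+$ is the direct sum of $X=X\beta_0$ and of a complex contracted
by $s$. We regard $i$ and $p$ as maps into and out of $X^+$ through this
summand, so that $ip=\pi\varpi$ on $X^+$. Put
\begin{equation}\label{h}
G=(1-Ms)(1-h_0d)(1+h_0d'),\qquad h=G\,\big(\pi s+(1-\pi)s'\big)\,G^{-1}.
\end{equation}
Each factor of $G$ is inverted by changing its sign.

\begin{lemma}
We have $[D^+,h]=1-ip$ and
\begin{equation}\label{side}
h^2=0,\qquad ph=0,\qquad \ker h=\im i\oplus\im h .
\end{equation}
The identities \eqref{side} hold for arbitrary $M$, $h_0$ and $i$ of the
right degrees such that $pi=1$ and $ph_0=0$.
\end{lemma}
\begin{proof}
Put $k=\pi s+(1-\pi)s'$. Its image is $\prod X\alpha_j$ and its kernel is
$\im i\oplus\prod X\alpha_j$. Since $Gi=i$ and $pG=p$, we get
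\eqref{side}. Next, the relations $[L_m,M]+M^2=0$, $[D,h_0]=1-\pi$ and
$h_0\pi=\pi h_0=0$ give
\begin{align*}
D^+(1-Ms)&=(1-Ms)(D+d),\\
(D+d)(1-h_0d)&=(1-h_0d)(D+\pi d),\\
\big(D+\pi d+(1-\pi)d'\big)(1-h_0d')&=(1-h_0d')(D+\pi d).
\end{align*}
Hence $G^{-1}D^+G=D+\pi d+(1-\pi)d'$. The commutator of this operator
with $k$ is $\pi(1-\varpi)+(1-\pi)=1-ip$.
\end{proof}

\subsection{Truncation}\label{Truncation}
The series used so far may diverge, so we replace them by polynomials.
Let $X$ be $\g$ or $Z$. For a large integer $N$, let $\ol m$ and $\ol i$
be obtained from $m$ and $i$ by discarding the words of length greater
than $N$. We still have $p\ol i=1$. Let $\ol h_0$ be obtained from $h_0$
by discarding the terms of order greater than $N$ and composing on both
sides with $1-\ol ip$. Define $\ol h$ by \eqref{h}, using $M(\ol m)$,
$\ol h_0$ and $\ol i$, and put $\ol D=L_{\ol m}+M(\ol m)\varpi+d$. Then
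$\ol h$, $\ol i$ and $p$ satisfy \eqref{side} exactly, and
\begin{equation}\label{theta}
[\ol D,\ol h]=1-\ol ip+\Theta
\end{equation}
for some error term $\Theta$. Both $\ol h$ and $\Theta$ are finite sums of
polynomial operators multiplied by words in $d,s,d',s',\varpi$. So Lemma
\ref{Basic} applies to them.

These operators are given by fixed formulas in terms of operators whose
orders are bounded below independently of $N$. Therefore there is an
integer $c\geq1$, \emph{independent of $N$}, such that for both complexes
and all large $N$:
\begin{itemize}
\item[-] $p$ vanishes on the series of order at least $c$,
\item[-] $h_0$ and $\ol h$ have order at least $-c$,
\item[-] $\Theta$ has order at least $N-c$.
\end{itemize}
We fix such an $N$ with $N\geq3c+4$. In what follows, $O(\cdot)$ refers to
$\rho\to0$ with $N$ fixed. The subspace
$\im\ol h=\ker\ol h\cap\ker p$ is closed for the norms and for the
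filtration by the order.

\section{The Kuranishi family}\label{Family}

\subsection{The linearized equation}\label{Linear}
For $\Phi,\Psi\in\g^+$, denote by $\phi,\psi\in\g$ their
$\beta_0$-components, and put
\[
[\Phi,\Psi]=L_\phi\Psi-(-1)^{|\Phi||\Psi|}L_\psi\Phi .
\]
This makes $(\g^+,d)$ into a dg Lie algebra. It is the semidirect product
of $\g$ with an abelian ideal on which $\g$ acts by $L$. We have
$\ol D=d+\ad\ol m$. For $\Phi$ of degree $1$, put
\[
F(\Phi)=\ol m^2+\ol D\Phi+L_\phi\Phi,\qquad D_\Phi=\ol D+\ad\Phi .
\]
Then $F(\Phi)=0$ is the Maurer--Cartan equation for $\ol m+\Phi$, and the
$\beta_0$-component of $F(\Phi)$ is $(\ol m+\phi)^2$. As in any dg Lie
algebra, we have
\begin{gather}
D_\Phi F(\Phi)=0,\qquad D_\Phi^2=\ad F(\Phi),\label{bianchi}\\
F(\Phi)-F(\Phi')=D_{(\Phi+\Phi')/2}(\Phi-\Phi').\label{quadratic}
\end{gather}
For $\Psi\in\ker\ol h$, it follows from \eqref{theta} that
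\begin{equation}\label{E}
\ol hD_\Phi\Psi=\Psi-\ol ip\Psi+E_\Phi\Psi,
\end{equation}
where
\[
E_\Phi\Psi=\Theta\Psi+[L_\phi,\ol h]\Psi\pm[L_\psi,\ol h]\Phi\pm L_\psi(\ol h\Phi).
\]
By \eqref{E}, the operator $E_\Phi$ maps $\ker\ol h$ into $\im\ol h$. Call
$\Phi$ \emph{admissible} if $\|\Phi\|_\rho\leq2\rho^{c+2}$ and
$\|\ol h\Phi\|_{2\rho}\leq\rho^2$.

\begin{lemma}
If $\rho$ is small enough, then $\|E_\Phi\|_\sigma\leq1/2$ for all
admissible $\Phi$ and all $\sigma\in[\rho/2,\rho]$.
\end{lemma}
\begin{proof}
By Lemma \ref{Basic}, the first term of $E_\Phi$ has norm $O(\rho^{N-c})$,
and the next two have norm $O(\rho^{-c-1})\|\Phi\|_\rho=O(\rho)$. By
\eqref{cauchy}, the last one has norm at most
$\rho^{-1}\|\ol h\Phi\|_{2\rho}\leq\rho$.
\end{proof}

\subsection{The nonlinear equation}\label{Nonlinear}

\begin{proposition}
Let $\rho$ be small enough. For each $\delta\in\g^+$ of degree $1$ with
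$\|\delta\|_{2\rho}<\rho^{2c+3}$, there is a unique $\Psi\in\im\ol h$ of
degree $1$ with $\|\Psi\|_\rho\leq\rho^{c+2}$ such that
$K(\delta)=\delta+\Psi$ satisfies $\ol hF(K(\delta))=0$. The element
$\Phi=K(\delta)$ is admissible and depends holomorphically on $\delta$.
Moreover,
\begin{align}
\Psi&=-(1+E_{\delta+\Psi/2})^{-1}\,\ol hF(\delta),\label{psi}\\
F(\Phi)&=(1+E_\Phi)^{-1}\,\ol i\,pF(\Phi).\label{F}
\end{align}
\end{proposition}
\begin{proof}
The polynomial $\ol m^2$ has order greater than $N$. So \eqref{cauchy}
gives $\|F(\delta)\|_\rho=O(\rho^{2c+3})$, and hence
$\|\ol hF(\delta)\|_\rho=O(\rho^{c+3})$. For $\Psi$ in the given ball of
$\im\ol h$, the element $\delta+\Psi$ is admissible, because
$\ol h(\delta+\Psi)=\ol h\delta$. By \eqref{quadratic} and \eqref{E},
\[
Q(\Psi):=\Psi-\ol hF(\delta+\Psi)=-\ol hF(\delta)-E_{\delta+\Psi/2}\Psi
\]
and $Q(\Psi)-Q(\Psi')=-E_{\delta+(\Psi+\Psi')/2}(\Psi-\Psi')$. By Lemma
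\ref{Linear}, $Q$ is a contraction of this ball. Its fixed point satisfies
\eqref{psi} and is a uniform limit of holomorphic functions of $\delta$.

The element $F(\Phi)$ lies in $\ker\ol h$ and has finite norm at the
radius $\rho/2$. By \eqref{bianchi} and \eqref{E}, we have
$(1+E_\Phi)F(\Phi)=\ol ipF(\Phi)$. This proves \eqref{F}.
\end{proof}

\subsection{Convergent minimal models}\label{Minimal}
Put $\Phi^0=K(0)$ and $m^0=\ol m+\phi^0$. By \eqref{psi}, we have
\begin{equation}\label{small}
\|\Phi^0\|_\rho=O(\rho^{N-c})=O(\rho^{2c+4}).
\end{equation}
The element $\Phi^0$ does not depend on $\rho$, since it is the limit of
the iterates $Q^k(0)$. For the same reason, neither does the germ of
$t\mapsto K(\ol it)$.

\begin{theorem}
The element $m^0$ is a convergent minimal model of $A$.
\end{theorem}
\begin{proof}
For $\delta=0$, the map $Q$ preserves the elements of order at least
$N-c$. So $\Phi^0$ and $F(\Phi^0)$ have order at least $N-c$. Hence
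$pF(\Phi^0)=0$, and $F(\Phi^0)=0$ by \eqref{F}. Thus $m^0$ is a convergent
$A_\infty$-structure and $m^0-m$ has order at least $2c+4$.

It remains to see that $m^0$ is isomorphic to $m$. This is finite
determinacy \cite{ToenFinitude}, which we can read off from $h_0$. Suppose
that $m+\eta$ is an $A_\infty$-structure and that $\eta$ has order
$k\geq2c+4$. Then $p\eta=0$ and $[m,\eta]=-\eta^2$, so that
$\eta=[m,\xi]-h_0(\eta^2)$ with $\xi=h_0\eta$ of order at least $k-c$. It
follows that $e^{\ad\xi}(m+\eta)-m$ has order at least $2k-2c>k$. We
repeat this step. The product of the automorphisms $e^\xi$ converges
formally to an isomorphism of $A_\infty$-algebras.
\end{proof}

\subsection{Formal versality}\label{Formal}
The cohomology of $\g$ is $Y=\HH^*(A)$. For $t$ near $0$ in $\HH^2(A)$,
put
\[
m(t)=\ol m+\varpi K(\ol it),\qquad \kappa(t)=pF(K(\ol it))\in\HH^3(A).
\]
The \emph{Kuranishi space} of $A$ is the analytic germ $S$ defined by the
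components of $\kappa$. By \eqref{F}, $m(t)$ is a convergent deformation
of $m^0$ over $S$, and $m(t)^2=0$ at each point of $S$.

\begin{theorem}
The completion of $m(t)$ at $0\in S$ is a miniversal formal curved
deformation of $A$.
\end{theorem}
\begin{proof}
Endow $\g^+$ with the differential $D^0=D_{\Phi^0}$. The projection onto
$(\g,\ad m^0)$ is a morphism of dg Lie algebras whose kernel is
contracted by $s$. So they have the same deformation functor. We use the
formal Kuranishi theorem \cite{GoldmanMillson}: if a dg Lie algebra has
finite-dimensional $H^1$, the Maurer--Cartan elements which lie in a
complement of the coboundaries form a hull of its deformation functor.

Let us show that $\ker\ol h$ is such a complement. The operator
$E_{\Phi^0}$ raises the order. By \eqref{E}, $\ol hD^0$ is therefore
bijective on $\im\ol h$, now taken among formal series. Hence
\[
\g^+=\ker\ol h\oplus D^0(\im\ol h).
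\]
The subcomplex $\im\ol h\oplus D^0(\im\ol h)$ is acyclic and has
codimension $\dim Y$. By Theorem \ref{Minimal}, this is the dimension of
the cohomology of $\g^+$. So the quotient has zero differential, and the
space of coboundaries is $D^0(\im\ol h)$.

Now let $\Lambda$ be an Artinian local algebra, and let
$\Phi\in\Phi^0+(\ker\ol h)^1\ten\fm_\Lambda$. By \eqref{quadratic} and the
bijectivity of $\ol hD^0$ on $\im\ol h$, a solution of $\ol hF(\Phi)=0$ is
determined by $t=p\Phi$. So it equals $K(\ol it)$. By \eqref{F}, it
satisfies $F(\Phi)=0$ if and only if $\kappa(t)=0$.
\end{proof}

\begin{corollary}
Every formal curved deformation of $A$ over $\C[[\tau]]$ is equivalent,
modulo any prescribed power of $\tau$, to a convergent deformation over a
disc.
\end{corollary}
\begin{proof}
It is induced by a formal solution $t(\tau)$ of $\kappa(t)=0$. By Artin's
theorem \cite{Artin}, a formal solution of analytic equations can be
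approximated to any order by a convergent one.
\end{proof}

For instance, this applies to the deformation quantization of any Poisson
structure on a projective manifold. It does not say that the particular
series constructed in \cite{Kontsevich} converges.

\subsection{Analytic versality}\label{Analytic}

\begin{theorem}
\begin{enumerate}[1)]
\item Every convergent deformation $\tilde m$ of $m^0$ over an analytic
germ $T$ is equivalent to the pullback of $m(t)$ along a holomorphic map
$T\to S$.
\item Assume that $\|m^0\|_\sigma<\infty$. If a curved
$A_\infty$-structure $\tilde m$ is close enough to $m^0$ in $\g_\sigma$,
then $f\,m(t)=\tilde mf$ for a point $t\in S$ and a convergent
substitution $f$. These tend to $0$ and to the identity as $\tilde m$
tends to $m^0$.
\end{enumerate}
\end{theorem}
\begin{proof}
We prove both statements together. In the second one, $\equiv$ stands for
equality. Choose $\rho$ so small that $\tilde m$ and $\Phi^0$ have finite
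norm at the radius $4\rho$. All the constructions below are holomorphic in
$\tilde m$ near $m^0$.

\noindent\emph{First step: We lift $\tilde m$ to $\g^+$.} Write
$\Phi^0=\phi^0+a$. The equation $F(\Phi^0)=0$ gives $(L_{m^0}+d)a=0$, and so
$a=(L_{m^0}+d)sa$. Put
\[
\delta=(\tilde m-\ol m)+(L_{\tilde m}+d)sa .
\]
Then $\delta$ is close to $\Phi^0$ at the radius $2\rho$, and
$F(\delta)=\tilde m^2+L_{\tilde m^2}sa\equiv0$. By \eqref{small}, we can
define
\[
\Phi=\Phi(\lambda,t)=K(\lambda\delta+\ol it)
\]
for $|\lambda|<2$ and small $t$. We have $\Phi(0,t)=K(\ol it)$ and, by
\eqref{psi}, $\Phi(1,0)\equiv\delta$. Write $F=F(\Phi)$.

\noindent\emph{Second step: We join $\lambda=1$ to $\lambda=0$ inside a
gauge orbit.} Put
\[
\Xi=(1+E_\Phi)^{-1}\ol h\delta,\qquad v=pD_\Phi\Xi-p\delta,\qquad
\vartheta=\partial/\partial\lambda+v\cdot\partial/\partial t,
\]
and let $\Gamma=\vartheta\Phi-D_\Phi\Xi$. Since $\ol h\Phi=\lambda\ol h\delta$
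and $p\Phi=\lambda p\delta+t$, we have $\ol h\Gamma=0$ and $p\Gamma=0$.
Moreover, \eqref{bianchi} gives
\[
\vartheta F=D_\Phi\vartheta\Phi=D_\Phi\Gamma+[F,\Xi].
\]
Apply $\ol h$ and use that $\ol hF=0$ identically. At the radius $\rho/2$,
we obtain
\[
\Gamma=-(1+E_\Phi)^{-1}\,\ol h[F,\Xi].
\]
By \eqref{F}, both $\Gamma$ and $\vartheta(pF)=p(D_\Phi\Gamma+[F,\Xi])$ are
therefore linear functions of the finite-dimensional vector $pF$, with
holomorphic coefficients.

If $\tilde m=m^0$, then $\delta=\Phi^0$ lies in $\im\ol h$, so that $\Xi=0$
and $v=0$. For $\tilde m$ near $m^0$, the integral curve $t(\lambda)$ of
$\vartheta$ with $t(1)=0$ thus exists on $[0,1]$. Along it, $pF$ satisfies a
linear differential equation, and $pF\equiv0$ at $\lambda=1$. Hence
$pF\equiv0$ and $\Gamma\equiv0$ on the whole curve. In particular,
$\kappa(t(0))\equiv0$. By taking $\beta_0$-components, we get a path
$\mu_\lambda$ in $\g^1_\rho$ and a small $\xi_\lambda\in\g^0_\rho$ with
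\[
\mu_1\equiv\tilde m,\qquad \mu_0=m(t(0)),\qquad
\dot\mu_\lambda\equiv[\mu_\lambda,\xi_\lambda].
\]

\noindent\emph{Third step: We integrate $\xi_\lambda$.} In the Banach
algebra $R_{\rho/2}$, solve the equations
$\dot y_j=\xi_\lambda(x_j)(y_1,\dots,y_n)$ with $y_j=x_j$ at $\lambda=1$.
Since $\xi_\lambda$ is small, the solution exists on $[0,1]$ and satisfies
$\|y_j\|_{\rho/2}<3\rho/4$. The substitution $f_\lambda:x_j\mapsto y_j$
satisfies $\dot f_\lambda=f_\lambda\xi_\lambda$. The
$f_\lambda$-derivation $\nu_\lambda=f_\lambda\mu_\lambda-\tilde mf_\lambda$
then satisfies $\nu_1\equiv0$ and
$\dot\nu_\lambda\equiv\nu_\lambda\xi_\lambda$. This is a linear
differential equation with bounded coefficients for the elements
$\nu_\lambda(x_j)$ of $R_{\rho/4}$. So $\nu_0\equiv0$, and $t=t(0)$,
$f=f_0$ are as required.
\end{proof}

\section{Hochschild invariants of the curved fibres}\label{Fibres}

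\subsection{Finite models}\label{Finite}
Let $m(t)$ be any convergent deformation of $m^0$. Let $X$ be $\g$ or $Z$,
let $Y$ be its cohomology at $t=0$, and put
$D_t=L_{m(t)}+M(m(t))\varpi+d$ on $X^+$.

\begin{lemma}
Let $\rho$ be small enough. For $t$ near $0$, there are holomorphic
families of operators $i_t$, $p_t$, $h_t$ and $d_t$, bounded uniformly for
the radii in $[\rho/2,\rho]$, which make $(Y,d_t)$ into a strong
deformation retract of $(X^+,D_t)$. This holds at each point where
$m(t)^2=0$, and also for formal cochains over the completion of the base.
\end{lemma}
\begin{proof}
By \eqref{small}, we may assume that $\phi=m(t)-\ol m$ satisfies
$\|\phi\|_{2\rho}\leq\rho^{c+2}$. On $\ker\ol h$, we have
$\ol hD_t=1-\ol ip+E_t$, where
\[
E_t=\Theta+[L_\phi,\ol h]+\ol h\big(M(m(t))-M(\ol m)\big)\varpi .
\]
This operator has norm $O(\rho)$ by Lemma \ref{Basic} and \eqref{M}. Put
\[
h_t=(1+E_t)^{-1}\ol h,\quad i_t=(1-h_tD_t)\ol i,\quad
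p_t=p(1-D_th_t),\quad d_t=pD_ti_t .
\]
They are bounded because $\ol i$ has polynomial values and $pD_t$ depends
on only finitely many coefficients. When $D_t^2=0$, we have a decomposition
\[
X^+=\im\ol h\oplus D_t(\im\ol h)\oplus(\ker\ol h\cap\ker\ol hD_t).
\]
The last summand is a subcomplex, with inclusion $i_t$ and projection $p_t$.
The operator $h_t$ inverts $D_t$ on the second summand and vanishes on the
others. Since $E_0$ raises the order, the same formulas apply to formal
cochains over the completed base.
\end{proof}

\subsection{The Gauss--Manin connection}\label{GM}
Assume that the base is smooth, with coordinates $t_j$. Let $u$ be a
variable of degree $2$, let $b_t$ be the differential of $Z$ given by
$m(t)$, and let $B$ be the transpose of Connes' operator. The complex
$(Z[[t,u]],b_t+uB)$ is dual to the negative cyclic complex of the completed
deformation. Let $\ch$ be its cohomology.

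E.~Getzler's connection \cite{Getzler} (see also \cite{Sheridan, AmorimTu})
is given by operators
\[
\nabla_j=\partial/\partial t_j+u^{-1}e_j+e'_j
\]
which commute with $b_t+uB$, and it is flat on cohomology. Here $e_j$
inserts $\partial m/\partial t_j$ into an operation $m(t)$, while $e'_j$
inserts it into a word and rotates the result. We only need two evident
estimates, for radii $\sigma<\sigma'$ in $[\rho/2,\rho]$. The operators
$e_j$ and $e'_j$ have polynomially many terms in the lengths of the words
involved, so they are bounded from $Z_{\sigma'}$ to $Z_\sigma$, with a bound
depending only on $\sigma'-\sigma$. The operator $B$ sends a word to the
signed sum of its rotations, so its norm from $Z_{\sigma'}$ to $Z_\sigma$ is
at most $C/(\sigma'-\sigma)$.

Call a series $\sum_kA_k(t)u^k$ \emph{Gevrey} if the $A_k$ are holomorphic
on a common neighbourhood of $0$, where they satisfy
$\|A_k\|\leq C^{k+1}k!$. Recall that the Hodge-to-de Rham spectral sequence
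of every $\Z$-graded smooth and proper dg algebra over $\C$ degenerates, by
D.~Kaledin's theorem \cite{Kaledin}.

\begin{theorem}
Assume that the Hodge-to-de Rham spectral sequence of $A$ degenerates. For
every convergent deformation of $m^0$ over a smooth germ, $\ch$ has a basis
over $\C[[t,u]]$ in which $\nabla=d+u^{-1}\mathcal{A}(t,u)$ with
$\mathcal{A}$ Gevrey. In the $\Z$-graded case, $\mathcal{A}$ is a polynomial
in $u$, and so the Gauss--Manin connection and the period map converge.
\end{theorem}
\begin{proof}
Extend $B$ by zero to $Z^+$ and apply the homological perturbation lemma to
Lemma \ref{Finite}. We obtain a differential $d_\infty$ on $Y[[t,u]]$ and
mutually inverse homotopy equivalences with $Z[[t,u]]$,
\[
i_\infty=\varpi\sum_{k\geq0}(-uh_tB)^ki_t,\qquad
p_\infty=\sum_{k\geq0}p_t(-uBh_t)^k\varpi .
\]
The degeneration means that $d_\infty=0$ at $t=0$. So $p_\infty i_\infty$
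is the identity at $t=0$, and is invertible. The operator
$(p_\infty i_\infty)^{-1}p_\infty\nabla_ji_\infty$ has the form
$\partial/\partial t_j+a_j$ and commutes with $d_\infty$. Thus
$\partial d_\infty/\partial t_j=[d_\infty,a_j]$, and $d_\infty=0$ by
induction on the order in $t$. It follows that $p_\infty i_\infty=1$ and
$\ch=Y[[t,u]]$, with
\[
\mathcal{A}_j=p_\infty\big(u\,\partial i_\infty/\partial t_j+(e_j+ue'_j)i_\infty\big).
\]

The coefficient of $u^k$ in $\mathcal{A}_j$ is a sum of $O(k^2)$ products.
Each contains at most $k$ factors $B$, at most one factor $e_j$ or $e'_j$,
and at most $k+2$ uniformly bounded factors. Spend half of the interval
$[\rho/2,\rho]$ on $e_j$ or $e'_j$, and a length $\rho/4k$ on each factor
$B$. The product then has norm at most $C^{k+1}k^k$, so $\mathcal{A}$ is
Gevrey.

In the $\Z$-graded case, $\mathcal{A}$ is homogeneous and $Y$ lives in
finitely many degrees, so only finitely many powers of $u$ occur. For $u=1$
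we get a holomorphic flat connection on a trivial bundle whose Hodge
filtration is constant. Its fundamental solution, which defines the period
map, is holomorphic.
\end{proof}

\subsection{Convergent Hochschild invariants}\label{Invariants}
Let us return to the family over $S$, and fix a small $\rho$. For $t\in S$
near $0$, the spaces $\bigcup_{\sigma>\rho/2}\g_\sigma$ and
$\bigcup_{\sigma>\rho/2}Z_\sigma$ are complexes for the differentials given
by $m(t)$. We call the cohomology of the first the \emph{convergent
Hochschild cohomology} of the fibre. The dual of the cohomology of the second
is its \emph{convergent Hochschild homology}.

\begin{corollary}
Near $0\in S$, both are finite-dimensional, with upper semicontinuous
dimension, and at $t=0$ they are the Hochschild cohomology and homology of
$A$. If the Hodge-to-de Rham spectral sequence of $A$ degenerates, the
convergent Hochschild homology has constant dimension.
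\end{corollary}
\begin{proof}
By Lemma \ref{Finite}, they are computed by the complexes $(Y,d_t)$, and
$d_0=0$. Under the last hypothesis, the proof of Theorem \ref{GM} shows that,
for $X=Z$, the matrix $d_t$ vanishes on every holomorphic arc through $0$ in
$S$. So it vanishes at all points of $S$ near $0$.
\end{proof}

\begin{example}
Let $V$ be a projective K3 surface and $A$ the derived endomorphism algebra
of a generator of its perfect complexes having $\mathcal{O}_V$ as a summand.
Since $\HH^3(A)=0$, the germ $S$ is smooth of dimension $22$. The map
$\HH^2(A)\to H^2A$ is nonzero on $H^2(V,\mathcal{O}_V)$, so the general fibre
has nonzero curvature. Nevertheless, every fibre near $0$ has convergent
Hochschild homology of dimension $24$.
\end{example}

\section{Frobenius manifolds}\label{Frobenius}

\subsection{The normal form of a Gevrey connection}\label{Normal}
Let $\nabla=d+u^{-1}\mathcal{A}(t,u)$ be a flat connection in the variables
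$t$ on $\C[[t,u]]^r$. By the formal Birkhoff factorization, there is a unique
matrix $P$ over $\C[[t,u]]$ with $P(0,u)=1$ such that
$P^{-1}\nabla P=d+u^{-1}\mathcal{B}(t)$ with $\mathcal{B}$ independent of
$u$, \emph{cf.}\ \cite{Barannikov, Iritani}. The following is a variant of a
result of \cite{Iritani}. We include a proof.

\begin{proposition}
If $\mathcal{A}$ is Gevrey, then $\mathcal{B}$ converges.
\end{proposition}
\begin{proof}
Contract the equation $u\,dP+\mathcal{A}P=P\mathcal{B}$ with
$\sum t_j\partial/\partial t_j$. Let $A_{n,k}$, $P_{n,k}$ and $B_n$ be the
parts of degree $n$ in $t$ of the coefficients of $u^k$ in the resulting
matrices. For $n\geq1$, we get
\begin{align*}
B_n&=\sum_{j=1}^{n}A_{j,0}P_{n-j,0}-\sum_{j=1}^{n-1}P_{n-j,0}B_j,\\
nP_{n,k}&=\sum_{j=1}^{n-1}P_{n-j,k+1}B_j
-\sum_{j=1}^{n}\sum_{l=0}^{k+1}A_{j,l}P_{n-j,k+1-l}.
\end{align*}
Take sup norms on the unit polydisc. By hypothesis,
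$\|A_{j,l}\|\leq a_jC^ll!$ for a convergent series $a=\sum_{j\geq1}a_jz^j$. By
the implicit function theorem, the equations
\[
b=a(1+q)+qb,\qquad q=C\big(qb+3a(1+q)\big)
\]
have convergent solutions $b=\sum_{n\geq1}b_nz^n$ and $q=\sum_{n\geq1}q_nz^n$,
and their coefficients are nonnegative. Put $q_0=1$. For $0\leq n'<n$, we have
\[
\frac{(n'+k+1)!}{n'!}\leq n\,\frac{(n+k)!}{n!},\qquad
\sum_{l=0}^{k+1}l!\,(n'+k+1-l)!\leq3\,(n'+k+1)! .
\]
By induction on $n$, these inequalities give
\[
\|B_n\|\leq b_n,\qquad \|P_{n,k}\|\leq q_nC^k(n+k)!/n!
\]
for all $k$. So $P(t,0)$ converges, and so does
$\mathcal{B}=P(t,0)^{-1}\mathcal{A}(t,0)P(t,0)$.
\end{proof}

\subsection{Splittings of the Hodge filtration}\label{Splittings}
We now regard $A$ as $\Z/2$-graded, so that $S$ lies in $\HH^{even}(A)$. The
fibre $\ch_0$ of $\ch$ at $t=0$ carries a canonical connection in the variable
$u$ \cite{KKP, AmorimTu}. By a \emph{splitting}, we mean a basis of $\ch_0$
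over $\C[[u]]$ in one of the following situations:
\begin{enumerate}[1)]
\item The grading of $A$ lifts to $\Z$, and the basis is homogeneous.
\item The Hodge-to-de Rham spectral sequence degenerates, the $u$-connection
has a regular singularity, and its matrix in this basis is
$u^{-2}U_0+u^{-1}U_1$ with $U_0$ and $U_1$ constant.
\end{enumerate}
The first two conditions in 2) were conjectured in \cite{KKP} to hold for
every smooth and proper $A$. For recent work on this connection, see
\cite{Chen}.

\begin{lemma}
A splitting differs from the basis of Theorem \ref{GM} by a Gevrey matrix.
\end{lemma}
\begin{proof}
In case 1), we make all the choices of section \ref{Tame} homogeneous. Then
both bases of $\ch_0$ are homogeneous, and the matrix is polynomial in $u$.

Consider case 2). On cochains, $\nabla_{u\partial/\partial u}$ is a linear
combination of $u\partial/\partial u$, of an operator which multiplies each
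word by an affine function of its length, and of Getzler's operator
$u^{-1}e+e'$ for the convergent cochain $\sum(2-k)m^0_k$. The estimate in the
proof of Theorem \ref{GM} applies to it. So, in both bases, the connection is
defined over the differential field of Gevrey Laurent series. The transition
matrix is a horizontal morphism between two regular singular connections over
this field. Hence each of its entries $y=\sum y_nu^n$ satisfies an equation
\[
\theta^ry+g_{r-1}\theta^{r-1}y+\dots+g_0y=0,\qquad\theta=u\,d/du,
\]
in which, by Fuchs' criterion, the $g_j$ are Gevrey power series. For large
$n$, comparing the coefficients of $u^n$ gives
$|y_n|\leq\sum_{l\geq1}C^{l+1}l!\,|y_{n-l}|$. Since $l!\,(n-l)!\leq n!$, we get
$|y_n|\leq C_1^{n+1}n!$ by induction, for $C_1$ large.
\end{proof}

\subsection{Calabi--Yau algebras}
Assume moreover that $A$ is Calabi--Yau. Under the degeneration hypothesis,
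its formal deformations are unobstructed \cite{KKP, AmorimTu}. So $\kappa=0$
by Theorem \ref{Formal}, and $S$ is the germ of $\HH^{even}(A)$.

Recall the construction of K.~Saito and S.~Barannikov, \emph{cf.}\
\cite{Barannikov, AmorimTu}. It starts from a splitting compatible with the
Mukai pairing and the Calabi--Yau structure, and produces a formal Frobenius
manifold on the base of the miniversal deformation. Let $d+u^{-1}\mathcal{B}$
be the normal form of the connection on negative cyclic homology for this
splitting, and let $\omega$ be the constant vector given by the Calabi--Yau
structure. Up to sign, the flat coordinates are the primitives of the
components of $\mathcal{B}\omega$. In these coordinates the metric is
constant, and the structure constants are the entries of $\mathcal{B}$.

\begin{theorem}
Let $A$ be a smooth and proper Calabi--Yau dg algebra over $\C$, endowed with
a splitting as in subsection \ref{Splittings} which is compatible with the
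Mukai pairing and the Calabi--Yau structure. Then the associated formal
Frobenius manifold on $\HH^{even}(A)$ is the completion of an analytic one. In
particular, its potential has a positive radius of convergence.
\end{theorem}
\begin{proof}
By Theorem \ref{Formal}, we may use the convergent family over $S$ as the
miniversal deformation. Gevrey series are closed under products and inverses.
So Theorem \ref{GM} and Lemma \ref{Splittings} provide a basis of $\ch$
extending the splitting in which the connection matrix is Gevrey. The same is
true for the dual basis of negative cyclic homology. By Proposition
\ref{Normal}, $\mathcal{B}$ converges. The flat coordinates are therefore
holomorphic local coordinates on $S$, and the structure constants are
holomorphic functions of them.
\end{proof}

\end{document}
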